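\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\sn}{\mathsf n}
\newcommand{\sC}{\mathsf c}
\newcommand{\sM}{\mathsf M}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Fractal Weyl law with a depth-dependent exponent\\ for the Ruelle spectrum of Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth Anosov vector field on a closed manifold of dimension $n+1$ and let $V$ be a smooth potential. Faure and Tsujii proved that $-X+V$ has $O(\langle\omega\rangle^{n/(1+\beta_0)})$ Ruelle resonances in the region $\Re z>\gamma$, $\Im z\in[\omega,\omega+1]$. Their exponent is at least $n/2$ and does not depend on $\gamma$. We prove, for every Anosov flow, the bound $O(\langle\omega\rangle^{m(\gamma)+\epsilon})$, where $m(\gamma)$ is given by a variational formula in terms of entropy and Lyapunov exponents and tends linearly to $0$ at the edge of the spectrum. A zero-density estimate for the Ruelle zeta function follows. We also show that the function $m$ is optimal: in every odd dimension there are Anosov flows whose counting exponent is arbitrarily close to $m(\gamma)$ for all $\gamma$ simultaneously.
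\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Anosov flows and their resonances}

Let $\phi^t$ be the flow of a smooth Anosov vector field $X$ on a closed manifold $M$ of dimension $n+1$, and let $V\in C^\infty(M;\mathbb C)$. The transfer operators
\[
\cL^tu=e^{tA}u=e^{\int_0^tV\circ\phi^{-t'}dt'}\,u\circ\phi^{-t},\qquad A=-X+V,
\]
describe the evolution of observables. On suitable spaces of distributions $A$ has discrete spectrum \cite{BL,FS}. Its eigenvalues are the \emph{Ruelle resonances}. We study the number
\[
N(\gamma,\omega)=\sharp\{\text{resonances } z:\ \Re z>\gamma,\ \Im z\in[\omega,\omega+1]\},
\]
counted with multiplicity.

\subsection*{Dependence on the depth of the strip}

The fractal Weyl law of Faure and Tsujii \cite{FT} counts the states that fit on the trapped set at frequency $\omega$. It therefore gives the same exponent in every strip, and says nothing about how many of these states can decay slowly. For convex co-compact hyperbolic manifolds, Naud \cite{Na} and Dyatlov \cite{Dy} found that the exponent drops near the edge of the spectrum. Their proofs use the conformality of the dynamics and the smoothness of the stable and unstable foliations. A general Anosov flow has neither property. We obtain an exponent $m(\gamma)$ for all Anosov flows, and we show by examples that the whole graph of $m$ is sharp.

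\subsection*{Ideas of the proofs}

\begin{enumerate}
\item At frequency $\omega$ we cut a long-time transfer operator into pieces $K_w$ indexed by itineraries $w$. Each itinerary is stopped at a time of order $\log\omega$ that depends on its expansion rates. Stopping times of this kind appear in \cite{DZt} for Schottky groups.
\item The norm of $K_w$ is bounded by the volume lemma. Its rank is bounded by following wave packets attached to unstable graphs, with the covering argument of Douady and Oesterl\'e \cite{DO} and the singular value function of Falconer \cite{Fa}.
\item Itineraries with large amplitude have small total rank. The others have small total Hilbert--Schmidt norm in an adapted Hilbert space. Hilbert--Schmidt estimates are also the main tool of \cite{Dy}. The adapted norm is modelled on \cite{RS} and on the theory of $2$-summing operators \cite{Pi}.
\item For optimality we build a weight on a horseshoe whose transfer operator is close to a multiple of a large permutation matrix, in the spirit of the Walsh model of \cite{NZ}. We then turn the weight into a time change by subharmonicity, a method introduced for resonances by Christiansen \cite{Ch}.
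\end{enumerate}

\section{Results}

We use the following description of the spectrum. The notation is recalled in Section \ref{sec:anosov}.

\begin{thm}[Discrete spectrum {\cite{BL,FS}, \cite[Theorems 2.1 and 2.4]{FT}}]\label{thm:known}
The resonances form a discrete set, have finite multiplicity, and have real parts bounded above. The generalized eigenfunctions are distributions with wave front set in $E_u^*$. For each $\gamma$ there is $\kappa$ such that those with $\Re z>\gamma$ belong to $H^{-\kappa}(M)$.
\end{thm}

\subsection{Upper bound for the density of resonances in a strip}

Put $\psi=\Re V+\operatorname{div}X_{/E_s}$, where $\operatorname{div}X_{/E_s}=\frac d{dt}\log|\det d\phi^t_{/E_s}|\big|_{t=0}$. For an invariant probability measure $\mu$, let $h(\mu)$ be its entropy and set
\[
P(\mu)=h(\mu)+\int\psi\,d\mu,\qquad \Pr(\psi)=\sup_\mu P(\mu).
\]
At $\mu$-almost every point, list the absolute values of the $n$ nonzero Lyapunov exponents, stable and unstable together, in increasing order. Let $\lambda_1(\mu)\le\dots\le\lambda_n(\mu)$ be their integrals. Let $\Lambda_\mu$ be the continuous function on $[0,n]$ with $\Lambda_\mu(0)=0$ and slope $\lambda_i(\mu)$ on $[i-1,i]$. We define
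\begin{equation}\label{eq:m}
m(\gamma)=\sup_\mu\ \Lambda_\mu^{-1}\Big(\min\big\{h(\mu),\ 2(P(\mu)-\gamma)_+\big\}\Big),
\end{equation}
where the supremum is over all invariant probability measures.

\begin{thm}[Fractal Weyl law in a strip]\label{thm:main}
Let $X$ be a smooth Anosov vector field on a closed manifold and let $V\in C^\infty(M;\mathbb C)$. For every $\gamma\in\R$ and $\epsilon>0$ there is $C>0$ such that
\[
N(\gamma,\omega)\le C\langle\omega\rangle^{m(\gamma)+\epsilon}\qquad\text{for all }\omega\in\R.
\]
\end{thm}

The proof occupies Sections \ref{sec:anosov} to \ref{sec:proof}. To make the exponent explicit, suppose that the expansion rates on $E_u$ lie in $[\lambda^u_-,\lambda^u_+]$ and the contraction rates on $E_s$ lie in $[\lambda^s_-,\lambda^s_+]$. Put $\lambda_{\min}=\min(\lambda^u_-,\lambda^s_-)$ and $\beta=\min(\lambda^s_-/\lambda^u_+,\lambda^u_-/\lambda^s_+)$.

\begin{prop}[Size of the exponent]\label{prop:size}
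For every $\gamma$,
\begin{equation}\label{eq:size}
m(\gamma)\le\frac{2(\Pr(\psi)-\gamma)_+}{\lambda_{\min}}\qquad\text{and}\qquad m(\gamma)\le\min\Big\{\frac n{1+\beta},\,n-1\Big\}.
\end{equation}
If $\dim M=3$ and the flow preserves a smooth probability measure $\mathrm{vol}$, then $m(\gamma)<1$ exactly when $\gamma>\int(\Re V+\frac12\operatorname{div}X_{/E_s})\,d\mathrm{vol}$.
\end{prop}

Theorem \ref{thm:main} compares with earlier work as follows.
\begin{itemize}
\item Faure and Tsujii \cite{FT}, improving on \cite{FS}, proved $N(\gamma,\omega)=O(\langle\omega\rangle^{n/(1+\beta_0)})$, where $\beta_0\le1$ is the H\"older exponent of $E_u\oplus E_s$. By \eqref{eq:size}, Theorem \ref{thm:main} gains a power of $\omega$ for every flow in the range $\gamma>\Pr(\psi)-\frac{n\lambda_{\min}}{2(1+\beta_0)}$. The number $\beta$ is the H\"older exponent that the rates alone provide (see \cite{Ha}). If $\beta_0>\beta$, the bound of \cite{FT} can be the smaller one in wide strips. It also has no $\epsilon$-loss.
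\item For contact flows, the bound $O(\langle\omega\rangle^{n/2})$ is due to Datchev, Dyatlov and Zworski \cite{DDZ}. If the first band is isolated, most of its resonances approach one vertical line \cite{FT2}. In dimension three this is the line in Proposition \ref{prop:size}. We get a power saving to the right of it without a contact form or a gap.
\item Depth-dependent exponents are known for hyperbolic manifolds and open baker's maps \cite{Na,Dy,DJ,So,Cu}, for planar obstacle scattering \cite{Va}, and for damped waves \cite{An}.
\item For general Anosov flows the known lower bounds are sublinear in the height of the strip \cite{JZ,JT}.
\end{itemize}

\subsubsection{Heuristic meaning of the formula for $m(\gamma)$}

This paragraph is not used in the proofs. There are about $e^{th(\mu)}$ itineraries of length $t$ that are typical for $\mu$. Each has amplitude $e^{t\int\psi\,d\mu}$ and carries about $r_t=\prod_i\max(1,\omega e^{-t\lambda_i(\mu)})$ states of frequency $\omega$. Adding ranks gives at most $e^{th(\mu)}r_t$ resonances. A Hilbert--Schmidt estimate gives at most $e^{2t(P(\mu)-\gamma)}r_t$ resonances with $\Re z>\gamma$. Since $\min_te^{tH}r_t=\omega^{\Lambda_\mu^{-1}(H)}$, the better of the two counts leads to \eqref{eq:m}.

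\subsection{Optimality of the exponent}

Let $0<\lambda_1^0\le\dots\le\lambda_d^0$. Let $\Lambda^0$ be the continuous function on $[0,2d]$ with $\Lambda^0(0)=0$ and slope $\lambda_i^0$ on $[2i-2,2i]$. For a volume-preserving flow with constant exponents $\pm\lambda_i^0$ and $V=0$, formula \eqref{eq:m} becomes
\[
m_0(\gamma)=(\Lambda^0)^{-1}\Big(\min\Big\{\sum_i\lambda^0_i,\ 2\max(-\gamma,0)\Big\}\Big).
\]

\begin{thm}[The exponent is sharp in every strip]\label{thm:opt}
Let $d\ge1$, $0<\lambda^0_1\le\dots\le\lambda^0_d$ and $\epsilon>0$. There is a smooth volume-preserving Anosov flow in dimension $2d+1$, with all nonzero Lyapunov exponents within $\epsilon$ of $\pm\lambda_i^0$, such that for $V=0$ and every $\gamma\in\R$,
\[
m_0(\gamma)-\epsilon\ \le\ \limsup_{\omega\to+\infty}\frac{\log_+N(\gamma,\omega)}{\log\omega}\ \le\ m(\gamma)\ \le\ m_0(\gamma)+\epsilon .
\]
\end{thm}

This is proved in Section \ref{sec:opt}. Thus neither the factor $2$ in \eqref{eq:m}, nor the changes of slope, nor the limiting value can be improved.

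\begin{rem}
The theorem concerns specially constructed flows and a sequence of frequencies. A given flow need not attain $m(\gamma)$: for a suspension with constant roof and $V=0$, $N(\gamma,\omega)$ is bounded in $\omega$. We do not prove sharpness for Lyapunov spectra that are not symmetric about $0$.
\end{rem}

\subsection{Zeros and poles of the Ruelle zeta function}

Let $\zeta_R(z)=\prod(1-e^{-zT^\sharp})$, the product being over primitive closed orbits with periods $T^\sharp$. It extends meromorphically to $\mathbb C$ \cite{GLP,DZ}.

\begin{cor}[Zero-density estimate]\label{cor:zeta}
Assume that $E_u$ and $E_s$ are orientable. The number of zeros and poles of $\zeta_R$ with $\Re z>\gamma$ and $\Im z\in[\omega,\omega+1]$ is $O(\langle\omega\rangle^{m_\zeta(\gamma)+\epsilon})$ for every $\epsilon>0$, where $m_\zeta$ is given by \eqref{eq:m} with $\psi=0$. In particular $m_\zeta(\gamma)\le2(h_{\rm top}-\gamma)_+/\lambda_{\min}$.
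\end{cor}

\section{Anosov vector field and itineraries}\label{sec:anosov}

\subsection{Definitions and standard facts}

We fix a Riemannian metric and write $TM=E_u\oplus E_s\oplus\R X$ for the Anosov splitting, with $d_u=\dim E_u$ and $d_s=\dim E_s$. The flow lifts to $T^*M$ as $\tilde\phi^t=(d\phi^t)^{-\top}$. A covector splits as $\rho=\rho_u+\rho_s+\rho_0\in E_u^*\oplus E_s^*\oplus E_0^*$, where the three bundles annihilate $E_u\oplus\R X$, $E_s\oplus\R X$ and $E_u\oplus E_s$ respectively. For $t>0$ the lift expands $E_u^*$, contracts $E_s^*$ and preserves $\rho(X)$. Put $d_t(q,q')=\max_{0\le t'\le t}d(\phi^{t'}q,\phi^{t'}q')$. We use three known facts.

\begin{itemize}
\item[(R)] \emph{Ruelle's inequality} \cite{Ru2}, applied to $\phi^{\pm1}$. The entropy $h(\mu)$ is at most the integral of the sum of the unstable exponents. It is also at most the integral of the sum of the absolute values of the stable ones.
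\item[(V)] \emph{Volume lemma} \cite{BR}. For small $\epsilon_0$, the set $\phi^t\{q':d_t(q,q')\le\epsilon_0\}$ has volume at most $C|\det d\phi^t_{/E_s(q)}|$, uniformly in $q$ and $t\ge0$.
\item[(P)] \emph{Subadditive variational principle} \cite{CFH}. Let $\Phi_t(q)>0$ be continuous with $\Phi_{t+t'}\le\Phi_t\cdot\Phi_{t'}\circ\phi^t$. Suppose that $\sup_\mu\big(h(\mu)+\lim_t\frac1t\int\log\Phi_t\,d\mu\big)<P_0$. Then, for each $\epsilon_0>0$ and all large integers $T$, every set $E$ that is $\epsilon_0$-separated for $d_T$ satisfies $\sum_{e\in E}\Phi_T(e)\le e^{P_0T}$.
\end{itemize}
In \cite{CFH}, (P) is stated for maps. We apply it to $\phi^1$ and average measures along the flow, which changes neither term.

\begin{proof}[Proof of Proposition \ref{prop:size}]
The first inequality follows from $\Lambda_\mu(s)\ge s\lambda_{\min}$. Applying (R) to ergodic components gives $h(\mu)\le\Lambda_\mu(n-1)$, since the largest exponent is missing from one of the two sums. Hence $m\le n-1$.

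Next let $\Lambda_\mu(s)=h(\mu)$. Give the $i$-th smallest exponent the weight $\min\{1,(s-i+1)_+\}$, and let $s_u$ and $s_s$ be the mean total weights of the unstable and stable exponents, so that $s_u+s_s=s$. By (R), $s_s\lambda^s_-\le(d_u-s_u)\lambda^u_+$ and $s_u\lambda^u_-\le(d_s-s_s)\lambda_+^s$. Thus $\beta s\le n-s$.

In the three-dimensional volume-preserving case, $\Lambda_\mu(s)=s\lambda(\mu)$ with $\lambda(\mu)=-\int\operatorname{div}X_{/E_s}d\mu$. We have $h(\mu)\le\lambda(\mu)$, with equality only for $\mu=\mathrm{vol}$ \cite{BR}. Entropy is upper semicontinuous, so the supremum in \eqref{eq:m} is attained. Hence $m(\gamma)=1$ exactly when $2(\int\Re V\,d\mathrm{vol}-\gamma)\ge\lambda(\mathrm{vol})$.
\end{proof}

\subsection{A pressure inequality}

Until the end of Section \ref{sec:proof} we fix $\gamma$ and $s$ with $m(\gamma)<s<n$. Put $c=(s-m(\gamma))\lambda_{\min}/8$ and $\gamma'=\gamma-c$. Let $\sigma_1(t,q)\ge\dots\ge\sigma_n(t,q)$ be the singular values of the contracting cocycle $d\phi^t_{/E_s(q)}\oplus(d\phi^t_{/E_u(q)})^{-\top}$. Set
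\[
\varphi_t=\sigma_1\cdots\sigma_{\lfloor s\rfloor}\,\sigma_{\lfloor s\rfloor+1}^{\,s-\lfloor s\rfloor},\qquad
\theta_t(q)=\exp\int_0^t\big(\psi(\phi^{t'}q)-\gamma'\big)dt'.
\]
The function $\varphi_t$ is submultiplicative \cite{Fa}, and $\frac1t\int\log\varphi_t\,d\mu\to-\Lambda_\mu(s)$ by Oseledets' theorem.

\begin{lem}\label{lem:pressure}
There is $p\in[0,1]$ such that $\Phi_t=\theta_t^p\varphi_t^{1-p/2}$ has the following property. For each $\epsilon_0>0$ and all large integers $T$ there is a finite set $E\subset M$ with $\sum_{e\in E}\Phi_T(e)\le e^{-2cT}$, such that every $q\in M$ has some $e\in E$ with $d_T(q,e)<\epsilon_0$ and $\Phi_T(q)\le\Phi_T(e)$.
\end{lem}

\begin{proof}
By \eqref{eq:m}, $\min\{h(\mu),2(P(\mu)-\gamma)\}\le\Lambda_\mu(s)-8c$. So the points
\[
\big(h(\mu)-\Lambda_\mu(s),\ P(\mu)-\gamma-\tfrac12\Lambda_\mu(s)\big)
\]
avoid the quadrant $(-4c,\infty)^2$. They form a convex set, because both coordinates are affine in $\mu$. A separating line gives $p\in[0,1]$ such that $1-p$ times the first coordinate plus $p$ times the second is at most $-4c$. Therefore $h(\mu)+\lim\frac1t\int\log\Phi_t\,d\mu\le-3c$ for all $\mu$.

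Choose the points of $E$ one after the other, each maximizing $\Phi_T$ outside the open $d_T$-balls of radius $\epsilon_0$ about the previous ones. This set is separated, so (P) applies.
\end{proof}

\subsection{Itineraries}

We fix $\epsilon_0$ small enough for (V) and for the local product structure. We then take a large integer $T$, and then $\delta>0$ small depending on $T$. Let $(q_a)_{a\in\mathcal A}$ be a maximal $\delta$-separated set, and let $(\chi_a)$ be a smooth partition of unity with $\operatorname{supp}\chi_a\subset B(q_a,2\delta)$.

A word $w=a_1\dots a_k$ is \emph{admissible} if there are points $y_j\in B(q_{a_j},2\delta)$ with $y_{j+1}=\phi^{T+t_j}y_j$ and $0\le t_j\le\delta$. We write $|w|=k$ and put
\[
\theta_w=\prod_jC_*\theta_T(q_{a_j}),\qquad\varphi_w=\prod_jC_*\varphi_T(q_{a_j}),\qquad\Phi_w=\theta_w^p\varphi_w^{1-p/2}.
\]
Here $C_*\ge4$ depends only on $n$. It is the covering constant in the proof of Lemma \ref{lem:rank}.

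\begin{lem}\label{lem:sum}
The sum of $\Phi_w$ over admissible words of length $k$ is at most $C_\delta2^{-k}$.
\end{lem}

\begin{proof}
In this proof $C$ is independent of $T$ and $\delta$. For each admissible word fix points $y_j$ as above, and points $e_j\in E$ associated with $y_j$ by Lemma \ref{lem:pressure}. For small $\delta$, uniform continuity gives $\Phi_w\le\prod_jC\Phi_T(e_j)$.

Consider two words with the same sequence $(e_j)$, and let $y_j,y_j'$ be their points. Then $d_T(y_j,y'_j)\le2\epsilon_0$ for all $j$. Let $z_j$ be the intersection of the local unstable manifold of $y_j'$ with the local weak stable manifold of $y_j$. Then $z_{j+1}=\phi^{T+t_j'}z_j$, so the unstable distance from $y_j'$ to $z_j$ at least doubles at each step. It stays below $C\epsilon_0$. Hence there is $k_\delta$ such that $d(y'_{j+1},z_{j+1})\le\delta$ whenever $j\le k-k_\delta$.

Suppose also that the two words have the same $j$-th letter. Then $z_j$ is $C\delta$-close to $y_j$ in their weak stable manifold, so $d(y_{j+1},z_{j+1})\le C\delta$ and $d(y_{j+1},y'_{j+1})\le C\delta$. Thus, given $(e_j)$ and $a_j$, there are at most $C$ choices of $a_{j+1}$ when $j\le k-k_\delta$. At most $C_\delta C^k$ words therefore share a sequence $(e_j)$. The sum is at most $C_\delta(Ce^{-2cT})^k$, and we take $T$ large.
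\end{proof}

\section{Semi-classical analysis of the transfer operator}

Complex conjugation replaces $V$ by $\overline V$, so we may assume $\omega\to+\infty$. We use the semi-classical calculus with parameter $\hbar=1/\omega$, with wave front sets in the fibre-compactified cotangent bundle \cite[Appendix E]{DZb}. Sobolev norms are semi-classical. Constants may depend on all fixed parameters, but not on $\omega$.

An operator is \emph{negligible} if its norm is $O(\omega^{-N})$ for every $N$. The words and products used below have length $O(\log\omega)$ and uniformly bounded factors. Multiplying by such products, and summing over such words, therefore preserves negligibility.

\subsection{Localization near the trapped set}

Take $\vartheta\in C_c^\infty((0,\delta))$ with $\vartheta\ge0$ and $\int\vartheta=1$, and define
\[
Q=\int\vartheta(t)\,e^{-(\gamma'+i\omega)(T+t)}\cL^{T+t}\,dt,\qquad Q_a=Q\chi_a .
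\]
Integration by parts in $t$ shows that
\begin{equation}\label{eq:freq}
\|(X+i\omega)^NQ\|_{L^2\to L^2}\le C_N\qquad\text{for all }N.
\end{equation}
Let $\Sigma$ be the closure of $\{\rho(X)=-1\}$ in the compactified bundle. Choose $R\ge1$ with $|\rho_0|\le R/10$ on $\Sigma$. The functions $\alpha_u=|\rho_u|/\max(R,|\rho|)$ and $\alpha_s=|\rho_s|/\max(R,|\rho|)$ are continuous on the compactified bundle, and
\begin{equation}\label{eq:cone1}
\alpha_u+\alpha_s\ge0.9\qquad\text{on }\Sigma\cap\{|\rho|\ge R\}.
\end{equation}
If $T$ is large, then for $t\in[T,T+1]$,
\begin{equation}\label{eq:cone2}
\alpha_u(\rho)\ge0.1\ \Longrightarrow\ \alpha_u(\tilde\phi^t\rho)\ge0.5\ \text{ and }\ |\tilde\phi^t\rho|\ge4\max(R,|\rho|).
\end{equation}
The same holds for $\alpha_s$ and $\tilde\phi^{-t}$. Choose pseudo-differential operators $\Pi,\Theta_u,\Theta_s$ of order $0$, with principal symbols valued in $[0,1]$, such that for $\bullet=u,s$,
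\begin{gather*}
\WF(\Pi)\subset\{|\rho|<2R\},\qquad\WF(1-\Pi)\subset\{|\rho|>R\},\\
\WF(\Theta_\bullet)\subset\{\alpha_\bullet>0.1\},\qquad\WF(1-\Theta_\bullet)\subset\{\alpha_\bullet<0.4\}.
\end{gather*}

\begin{lem}\label{lem:micro}
The following operators are negligible between any two Sobolev spaces:
\begin{gather}
(1-\Theta_u)Q_a\Theta_u,\qquad\Pi Q_a\Theta_u,\qquad(1-\Theta_u)(1-\Pi^2)Q_a\Pi,\label{eq:out}\\
\Theta_sQ(1-\Theta_s),\qquad\Pi Q(1-\Pi^2)(1-\Theta_s),\qquad Q(1-\Theta_u)(1-\Pi^2)(1-\Theta_s).\label{eq:in}
\end{gather}
If $\kappa$ is large and then $\omega$ is large, we also have
\begin{equation}\label{eq:contr}
\|\Theta_sQ\|_{H^\kappa\to H^\kappa}\le\tfrac12,\qquad\|Q\Theta_u(1-\Pi^2)(1-\Theta_s)\|_{H^{-\kappa}\to H^{-\kappa}}\le\tfrac12 .
\end{equation}
\end{lem}

\begin{proof}
Conjugation by $\cL^t$ transports symbols by $\tilde\phi^t$. The operator $\hbar(A-\gamma'-i\omega)$ is elliptic outside $\Sigma$. A parametrix and integration by parts in $t$ show that $QB$ is negligible when $\WF(B)\cap\Sigma=\emptyset$. By a microlocal partition of unity, $B_1QB_2$ is therefore negligible provided no $\rho\in\Sigma\cap\WF(B_2)$ satisfies $\tilde\phi^t\rho\in\WF(B_1)$ for some $t\in[T,T+1]$.

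This condition follows from \eqref{eq:cone1} and \eqref{eq:cone2} in each of the six cases. In the third case, for example, $\rho'=\tilde\phi^t\rho$ would satisfy $|\rho'|>R$ and $\alpha_u(\rho')<0.4$. Then $\alpha_s(\rho')\ge0.5$, so $|\rho|\ge4R$ and $\rho\notin\WF(\Pi)$.

Finally, by \eqref{eq:cone2} the operators
\[
\langle\hbar D\rangle^{\kappa}\Theta_s\cL^t\langle\hbar D\rangle^{-\kappa}\cL^{-t}\qquad\text{and}\qquad\cL^{-t}\langle\hbar D\rangle^{-\kappa}\cL^t\,\Theta_u(1-\Pi^2)(1-\Theta_s)\langle\hbar D\rangle^{\kappa}
\]
have principal symbols bounded by $2^{-\kappa}$. So both norms in \eqref{eq:contr} are at most $C2^{-\kappa}+o(1)$, with $C$ independent of $\kappa$.
\end{proof}

\subsection{Norm of the operator attached to an itinerary}

On $L^2(M)$ put $K_a=\Pi Q_a\Pi$ and $K=\sum_aK_a=\Pi Q\Pi$. For $w=a_1\dots a_k$ write $K_w=K_{a_k}\cdots K_{a_1}$ and $Q_w=Q_{a_k}\cdots Q_{a_1}$.

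\begin{lem}\label{lem:norm}
If $|w|=O(\log\omega)$ and $w$ is not admissible, then $K_w$ is negligible. For large $\omega$, every word satisfies $\|K_w\|\le\omega^{n+2}\theta_w$.
\end{lem}

\begin{proof}
Let $|w|=O(\log\omega)$. By telescoping, $\Pi Q_w\Pi-K_w$ is a sum of fewer than $|w|$ terms $\Pi Q_{w''}(1-\Pi^2)Q_a\Pi K_{w'}$ with $w''$ nonempty. By \eqref{eq:out}, we may insert $\Theta_u$ to the right of each factor of $Q_{w''}$ in turn, up to negligible errors. The product then begins with $\Pi Q_{a_k}\Theta_u$, which is negligible. So $K_w-\Pi Q_w\Pi$ is negligible. If $w$ is not admissible, $Q_w=0$.

In general $Q_w$ is an average, over $t_1,\dots,t_k\in[0,\delta]$, of operators $u\mapsto g\cdot u\circ\phi^{-t}$ with $t=\sum(T+t_j)$. Orbits that follow $w$ with these times stay $\epsilon_0$-close when $\delta$ is small. Apply (V) at the orbit where $|g|$ is maximal, with initial point $y_1$. This gives
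\[
\|g\|_{L^1}\le C\theta_t(y_1)\le C\prod_j2\theta_T(q_{a_j}).
\]
The norms of $\Pi:L^2\to L^\infty$ and $\Pi:L^1\to L^2$ are $O(\omega^{(n+1)/2})$. Hence $\|K_w\|\le\omega^{n+2}2^{-|w|}\theta_w$ for $|w|\le k_1:=\lceil(n+2)\log_2\omega\rceil$. In particular $\|K_w\|\le\theta_w$ when $|w|=k_1$. A longer word is cut into blocks of length $k_1$ and one shorter block.
\end{proof}

\subsection{Rank of the operator attached to an itinerary}

Fix a small $\epsilon>0$. Put $\sigma(a)=\sigma_{\lfloor s\rfloor+1}(T,q_a)$ and $\sigma_w=\prod_j\sigma(a_j)$. We may assume $\sigma_1(T,\cdot)\le1/100$. Let $\mathcal W$ be the set of words with $\sigma_w\le\omega^{-1+\epsilon}$ such that no proper prefix has this property. Their lengths lie between $C^{-1}\log\omega$ and $C\log\omega$, and every longer word has exactly one prefix in $\mathcal W$. Set
\[
\mathcal R=\omega^{s+(2n+3)\epsilon}.
\]

\begin{lem}\label{lem:rank}
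For $w\in\mathcal W$, the operator $K_w$ is the sum of a negligible operator and an operator of rank at most $\mathcal R\varphi_w$.
\end{lem}

\begin{proof}
\emph{Step 1: charts.} Around each $q_a$ take flow box coordinates $(x,y,t)\in\R^{d_u}\times\R^{d_s}\times\R$ centred at $q_a$, with $X=\partial_t$, such that $\partial_x$ and $\partial_y$ are orthonormal bases of $E_u(q_a)$ and $E_s(q_a)$. The charts have a fixed radius and uniformly bounded derivatives. Choose $R_1\ge1$ such that the frequencies in $\WF(\Pi)$ are smaller than $R_1\omega/3$ in all charts. Let $\tilde\chi_a$ be a cutoff supported in $B(q_a,3\delta)$ and equal to $1$ on $\operatorname{supp}\chi_a$. Then
\[
K_w=\Pi Q\,S_{a_ka_{k-1}}\cdots S_{a_2a_1}\,\chi_{a_1}\Pi,\qquad S_{ba}=\chi_b\Pi^2Q\tilde\chi_a,
\]
and we regard $S_{ba}$ as an operator on $L^2(\R^{n+1})$.

It is negligible unless $d(\phi^Tq_a,q_b)\le C_T\delta$. In that case $\phi^T$ is given on $\operatorname{supp}\tilde\chi_a$ by a map $F(x,y,t)=(f(x,y),t+g(x,y))$. Cutting off its nonlinear part at scale $\delta$, we extend $F$ to a diffeomorphism of $\R^{n+1}$ of the same form, affine for large $(x,y)$, with
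\[
F(0)=o(1),\qquad dF=\operatorname{diag}(D_u,D_s,1)+o(1)\quad\text{everywhere}.
\]
Here $o(1)$ refers to $\delta\to0$ with $T$ fixed, and the matrix $D_s\oplus D_u^{-\top}$ has singular values $\sigma_i(T,q_a)$. We fix $\delta$ so that these errors are small compared with $\min_q\sigma_n(T,q)$.

\emph{Step 2: graphs and cells.} Let $\mathcal G$ be the set of maps $\Gamma=(G,H):\R^{d_u}\to\R^{d_s}\times\R$ with
\[
|G(0)|\le1,\qquad|dG|\le1,\qquad|dH|\le R_1,\qquad|d^j\Gamma|\le C_j\quad(j\ge2).
\]
The map $F$ sends the graph of $\Gamma$ to the graph of a map $\Gamma'=(G',H')$ with $|G'(0)|\le\frac12$, $|dG'|\le\frac12$ and $|dH'|\le R_1/2$. By the chain rule, $\sup|d^j\Gamma'|$ is at most $\frac12\sup|d^j\Gamma|$ plus a quantity controlled by the derivatives of lower order. We choose the $C_j$ inductively so that $\Gamma'\in\mathcal G$.

To $\Gamma$ we attach the coordinates $(x,\bar y,\bar t)=(x,y-G(x),t-H(x))$, with dual variables $(\xi,\eta,\varpi)$. Let $\zeta$ denote radial cutoffs equal to $1$ on the unit ball $\mathbb B$ and supported in $2\mathbb B$. In these coordinates define the \emph{cell}
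\[
P_{\Gamma,r}=\zeta\Big(\frac{\bar y}r\Big)\,\zeta\Big(\frac{D_x}{Lr\omega}\Big)\,\zeta\Big(\frac{D_{\bar y}}{R_1\omega}\Big)\,\zeta\Big(\frac{D_{\bar t}+\omega}{\omega^\epsilon}\Big).
\]
The constant $L\ge1$ is chosen below, and $r_0=1/(2L)$.

\emph{Step 3: evolution of a cell.} Let $\Gamma\in\mathcal G$ and $r_0\omega^{-1+\epsilon}\le r\le r_0$. Write $\sigma=\sigma(a)$ and $r'=\sigma r$. We claim that, uniformly in $\Gamma$ and $r$,
\begin{equation}\label{eq:step}
S_{ba}P_{\Gamma,r}=\sum_jP_{\Gamma_j,r'}B_j+\text{negligible},\qquad\Gamma_j\in\mathcal G,\quad\|B_j\|\le C,
\end{equation}
with at most $C_*\varphi_T(q_a)\sigma^{-s}$ terms.

Use the coordinates of $\Gamma$ at the source and those of $\Gamma'$ at the target. The inverse of $\phi^{T+t'}$ takes the form
\[
(x',\bar y',\bar t')\mapsto\big(x(x',\bar y'),\ \bar y(x',\bar y'),\ \bar t'-t'+e(x',\bar y')\big).
\]
The functions $\bar y$ and $e$ vanish at $\bar y'=0$. Moreover $\partial_{x'}x=D_u^{-1}+o(1)$ and $\bar y'=(D_s+o(1))\bar y$. So for $\|u\|\le1$, the function $v_0=Q\tilde\chi_aP_{\Gamma,r}u$ is supported in a fixed compact set and in $\bar y'\in r(2D_s\mathbb B+\frac\sigma2\mathbb B)$.

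The function $P_{\Gamma,r}u$ is a superposition, of total mass $O(\omega^{n+1})$, of the waves $\zeta(\bar y/r)e^{i(\xi x+\eta\bar y+\varpi\bar t)}$ with $|\xi|\le2Lr\omega$, $|\eta|\le2R_1\omega$ and $|\varpi|\le2\omega$. On the support of the image of such a wave we have $|\bar y'|\le r$, so all $x'$-derivatives of $\bar y$ and $e$ are $O(r)$. Hence the amplitude of the image has bounded $x'$-derivatives. The phase $\xi x+\eta\bar y+\varpi e$ has $x'$-derivatives of size $O(r\omega)$, and its $x'$-gradient differs from $D_u^{-\top}\xi$ by at most
\[
o(1)Lr\omega+C'r\omega\le\tfrac14\sigma Lr\omega .
\]
Here $C'$ does not depend on $L$, and this inequality fixes $L$. Since $r\omega\ge r_0\omega^\epsilon$, integration by parts in $x'$ shows that $v_0$ is negligible at frequencies $\xi'\notin Lr\omega(2D_u^{-\top}\mathbb B+\frac\sigma2\mathbb B)$. By \eqref{eq:freq} it is also negligible where $|\varpi'+\omega|>\omega^{\epsilon/2}$.

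In the coordinates of $\Gamma'$, the operator $\chi_b\Pi^2$ is, up to a negligible error, pseudo-differential with symbol in a bounded subset of $C_c^\infty$. It thus moves positions by at most $\omega^{-1+\epsilon/2}$ and frequencies by at most $\omega^{\epsilon/2}$, up to negligible errors. It also removes the frequencies $|\eta'|>R_1\omega/2$. So $v=\chi_b\Pi^2v_0$ is negligible outside the region
\[
\bar y'\in Y=r(2D_s\mathbb B+\sigma\mathbb B),\quad\xi'\in\Xi=Lr\omega(2D_u^{-\top}\mathbb B+\sigma\mathbb B),\quad|\eta'|\le\tfrac12R_1\omega,\quad|\varpi'+\omega|\le\tfrac12\omega^\epsilon .
\]
Take a partition of unity $(\zeta_j)$ on $Y$, smooth at scale $r'$, with $\zeta_j$ supported in a ball of radius $r'$ about a point $y_j\in Y$. Partition $\Xi$ into sets $\Xi_l$ contained in balls of radius $Lr'\omega/2$ about points $\xi_l\in\Xi$. The number of pairs $(j,l)$ can be kept below
\[
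C_*\prod_i\max\{1,\sigma_i(T,q_a)/\sigma\}=C_*\varphi_T(q_a)\sigma^{-s},
\]
with $C_*$ depending only on $n$. Up to a negligible error, $v$ is the sum of the functions $v_{jl}=\zeta_j(\bar y')1_{\Xi_l}(D_{x'})v$.

Set $\Gamma_{jl}=(G'+y_j,\ H'+\xi_l\cdot x'/\omega)$. It belongs to $\mathcal G$, since $|y_j|\le\frac12$ and $|\xi_l|/\omega\le\frac12$. Passing to its coordinates replaces $\bar y'$ by $\bar y'-y_j$, and replaces $\xi'$ by
\[
\xi'+\varpi'\xi_l/\omega=\xi'-\xi_l+O(r\omega^\epsilon).
\]
Multiplication by $\zeta_j$ moves $\eta'$ by $o(\omega)$, up to a negligible error. So all four cutoffs in $P_{\Gamma_{jl},r'}$ equal $1$ where $v_{jl}$ is concentrated, and $P_{\Gamma_{jl},r'}v_{jl}-v_{jl}$ is negligible. This proves \eqref{eq:step}.

The last two paragraphs also apply to $v=S_{ba}u$ with $\Gamma'=0$, $Y=\frac12\mathbb B$, $\Xi=\frac12R_1\omega\mathbb B$ and $r'=r_0$. So $S_{ba}$ itself has a decomposition \eqref{eq:step} with $r'=r_0$ and a bounded number of terms.

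\emph{Step 4: conclusion.} Decompose $S_{a_2a_1}$ in this way and apply \eqref{eq:step} for the letters $a_2,\dots,a_{k-1}$. Up to a negligible error, $K_w$ becomes a sum of at most $C\varphi_w\sigma_w^{-s}\le C\omega^s\varphi_w$ operators $\Pi Q\tilde\chi_{a_k}P_{\Gamma,r}B$, with $r\asymp\omega^{-1+\epsilon}$ and $\|B\|\le\omega^C$.

In the variables $(x,\bar y/r,\bar t)$, the function $e^{i\omega\bar t}\tilde\chi_{a_k}P_{\Gamma,r}u$ is supported in a set of bounded diameter, and its derivatives of order $j$ are $O(\omega^{\epsilon j+n+1})\|u\|$. Truncating its Fourier series at frequency $\omega^{2\epsilon}$ approximates $\tilde\chi_{a_k}P_{\Gamma,r}$, with negligible error, by an operator of rank $O(\omega^{2\epsilon(n+1)})$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:zeta} on the upper bound}\label{sec:proof}

\subsection{Large powers of $K$}

\begin{prop}\label{prop:powers}
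There is $C_0$ such that, for every $B>0$, all large $\omega$ and all $0\le\ell\le B\log\omega$, the operator $K^\ell$ is the sum of an operator of rank at most $\omega^\epsilon\mathcal R$ and an operator of norm at most $\omega^{C_0}$.
\end{prop}

\begin{proof}
Let $\mathcal W'$ be the set of admissible words in $\mathcal W$. By Lemma \ref{lem:sum}, $\sum_{w\in\mathcal W'}\Phi_w\le\frac12$ for large $\omega$. Define a Hilbert norm on $L^2(M)$ by
\[
\|u\|_*^2=\sum_{l\ge0}\ \sum_{w_1,\dots,w_l\in\mathcal W'}\Big(\prod_{i=1}^l\frac{\Phi_{w_i}}{\theta_{w_i}^2}\Big)\|K_{w_l}\cdots K_{w_1}u\|^2 .
\]
Lemma \ref{lem:norm} and the definition give
\begin{equation}\label{eq:star}
\|u\|\le\|u\|_*\le2\omega^{n+2}\|u\|,\qquad\sum_{w\in\mathcal W'}\frac{\Phi_w}{\theta_w^2}\|K_wu\|_*^2\le\|u\|_*^2 .
\end{equation}
By Lemma \ref{lem:rank}, for $w\in\mathcal W'$ there is a projector $\pi_w$, orthogonal for $\|\cdot\|_*$ and of rank at most $\mathcal R\varphi_w$, such that $K_w-\pi_wK_w$ is negligible.

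Fix $j$ and let $K^{(j)}$ be the sum of $K_w$ over the words of $\mathcal W$ of length $j$. The non-admissible words contribute a negligible operator. Call an admissible word \emph{heavy} if $\theta_w^2>\varphi_w$, and \emph{light} otherwise. Since $\Phi_w=\theta_w^p\varphi_w^{1-p/2}$ with $0\le p\le1$,
\[
\varphi_w\le\Phi_w\ \text{ for heavy }w,\qquad\theta_w^2\varphi_w\le\Phi_w^2\ \text{ for light }w.
\]
So the sum of $\pi_wK_w$ over heavy words has rank at most $\mathcal R$. The sum over light words is the composition of the two maps
\[
u\mapsto\big(\Phi_w^{1/2}\theta_w^{-1}K_wu\big)_w\qquad\text{and}\qquad(v_w)_w\mapsto\sum_w\theta_w\Phi_w^{-1/2}\pi_wv_w .
\]
For the norm $\|\cdot\|_*$, the first map is a contraction by \eqref{eq:star}. The square of the Hilbert--Schmidt norm of the second is at most
\[
\sum_{w\text{ light}}\theta_w^2\Phi_w^{-1}\mathcal R\varphi_w\le\mathcal R\sum_w\Phi_w\le\mathcal R/2 .
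\]
Hence at most $\mathcal R$ singular values of the composition exceed $2^{-1/2}$. It follows that $K^{(j)}$ is the sum of an operator of rank at most $2\mathcal R$ and a contraction for $\|\cdot\|_*$.

Every word of length $\ell$ factors uniquely as $w_1\dots w_lv$, where $w_i\in\mathcal W$ and $v$ has no prefix in $\mathcal W$. Here $l\le CB$ and $|v|\le C\log\omega$. Grouping words by the lengths of $w_1,\dots,w_l$, we write $K^\ell$ as a sum of $(\log\omega)^{O(B)}$ terms $K'K^{(j_l)}\cdots K^{(j_1)}$. Each $K'$ is a sum of operators $K_v$ of one length, so $\|K'\|\le\omega^{C}$ with $C$ independent of $B$. Each product $K^{(j_l)}\cdots K^{(j_1)}$ is the sum of an operator of rank at most $2l\mathcal R$ and a contraction for $\|\cdot\|_*$. We conclude by \eqref{eq:star}, with $C_0=C+n+3$.
\end{proof}

\subsection{Counting the resonances}

Let $\mathcal E$ be the sum of the generalized eigenspaces counted by $N=N(\gamma,\omega)$. It is invariant under $Q$. The eigenvalues of $Q$ on $\mathcal E$ are $\int\vartheta(t)e^{(z-\gamma'-i\omega)(T+t)}dt$. They have modulus at least $e^{cT}\cos\delta\ge2$.

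Take $\kappa$ large enough for Theorem \ref{thm:known} and \eqref{eq:contr}. For $u\in\mathcal E$ the function $\Theta_su$ is smooth, because $\alpha_s=0$ on $E_u^*$. So we may set
\[
I(u)=\|\Theta_su\|_{H^\kappa},\qquad J(u)=\|u\|_{H^{-\kappa}},\qquad\|u\|_{\mathcal E}^2=I(u)^2+J(u)^2 .
\]
Lemma \ref{lem:micro} gives
\begin{align}
I(Qu)&\le\tfrac12I(u)+O(\omega^{-\infty})J(u),\label{eq:I}\\
\|\Pi Q(1-\Pi^2)u\|_{L^2}&\le CI(u)+O(\omega^{-\infty})J(u),\label{eq:mid}\\
J(Qu)&\le\tfrac34J(u)+CI(u)+C\|\Pi u\|_{L^2}.\label{eq:J}
\end{align}
For the last line, write
\[
1=\Pi^2+(1-\Pi^2)\Theta_s+\Theta_u(1-\Pi^2)(1-\Theta_s)+(1-\Theta_u)(1-\Pi^2)(1-\Theta_s).
\]
In particular the norm of $Q$ on $\mathcal E$ is at most some $C_1\ge2$ independent of $\omega$.

Let $B=4(C_0+1)/\log2$ and $\ell=\lfloor B\log\omega\rfloor$, so that $\omega^{C_0+1}\le2^{\ell/2}$. Let $\|u\|_{\mathcal E}\le1$. By \eqref{eq:I}, $I(Q^ju)\le2$ for $j\le\ell$. By \eqref{eq:mid}, the vectors $e_j=\Pi Q(1-\Pi^2)Q^ju$ are bounded in $L^2$. We have $\Pi Q^{j+1}u=K\Pi Q^ju+e_j$, and so
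\[
\Pi Q^ju=K^j\Pi u+\sum_{i<j}K^{j-1-i}e_i .
\]
Require that the finite rank parts of $K^0,\dots,K^\ell$, given by Proposition \ref{prop:powers}, annihilate $\Pi u,e_0,\dots,e_{\ell-1}$. This defines a subspace of $\mathcal E$ of codimension at most $N'=(\ell+1)^2\omega^\epsilon\mathcal R$. On it $\|\Pi Q^ju\|\le C\ell\omega^{C_0}$ for $j\le\ell$, and \eqref{eq:J} gives $\|Q^\ell u\|_{\mathcal E}\le\omega^{C_0+1}$.

So at most $N'$ singular values of $Q^\ell$ on $\mathcal E$ exceed $2^{\ell/2}$, and none exceeds $C_1^\ell$. Therefore
\[
2^{\ell N}\le|\det Q^\ell_{/\mathcal E}|\le C_1^{\ell N'}2^{\ell N/2}.
\]
This gives $N\le2N'\log_2C_1\le\omega^{s+(2n+5)\epsilon}$ for large $\omega$. Since $s>m(\gamma)$ and $\epsilon>0$ are arbitrary, Theorem \ref{thm:main} is proved. \qed

\subsection{Differential forms and the zeta function}

By \cite{DZ}, $\zeta_R$ is an alternating product of entire functions indexed by $k=0,\dots,n$. The zeros of the $k$-th function are the resonances of minus the Lie derivative along $X$, acting on $k$-forms annihilated by $\iota_X$. The analogue of Theorem \ref{thm:known} for these operators is in \cite[Section 3]{DZ}.

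In local trivializations, $\cL^t$ is now composition with $\phi^{-t}$ followed by multiplication by a smooth matrix. The proof above applies with scalar cutoffs, and the constants change only by the rank of the bundle. The function $\psi$ was used only to bound $\|g\|_{L^1}$ in Lemma \ref{lem:norm}. The amplitude is now the $k$-th exterior power of $\tilde\phi^t$ on $E_u^*\oplus E_s^*$. Its norm is at most $C|\det d\phi^t_{/E_s}|^{-1}$ for all $t\ge0$, so that bound holds with $\psi=0$. This proves Corollary \ref{cor:zeta}. \qed

\section{Proof of Theorem \ref{thm:opt} about optimality}\label{sec:opt}

The notation of this section is independent of Sections \ref{sec:anosov} to \ref{sec:proof}, and $c>0$ denotes small constants. We write $\mathrm e(x)=e^{2\pi ix}$. Products and quotients of vectors are taken componentwise, except where a dot denotes the scalar product.

\subsection{Suspension flows and their determinants}

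Let $\ell$ be a large integer and $\alpha_0=(3+\sqrt5)/2$. For $1\le i\le d$ put
\[
k_i=\lfloor\ell\lambda^0_i/\log\alpha_0\rfloor,\qquad\alpha_i=\alpha_0^{k_i},\qquad\sM_i=\alpha_i+\alpha_i^{-1}\in\Z .
\]
Let $f(x_{-1},x_0)=(x_0,\sM x_0-x_{-1})$ on $\mathbb T^d\times\mathbb T^d$. Its orbits are the sequences with $x_{t+1}+x_{t-1}=\sM x_t$. Let $j>0$ be a multiple of all the $k_i$, and put $j_i=j/k_i$ and $T_j=\alpha_0^j+\alpha_0^{-j}\in\Z$. The recurrence of the Chebyshev polynomials gives
\begin{equation}\label{eq:cheb}
T_j\,x_{t,i}=x_{t+j_i,i}+x_{t-j_i,i}\pmod1 .
\end{equation}

Our flow will be the suspension of $f$ with a smooth roof $\tau$ such that $|\tau-\ell|<1$. It preserves a volume. As $\ell\to\infty$ its Lyapunov exponents tend to $\pm\lambda^0_i$, uniformly over invariant measures. By (R), $P(\mu)\le0$ and $h(\mu)\le\Lambda_\mu(2d)/2$. So $m\le m_0+\epsilon$ for large $\ell$. In view of Theorem \ref{thm:main}, only the lower bound remains to be proved.

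We work in the Banach algebra of functions on $\mathbb T^{2d}$ with finite Gevrey norm
\[
\|g\|_\rho=\sup_x\sum_\nu\frac{\rho^{|\nu|}}{(\nu!)^2}|\partial^\nu g(x)| .
\]
The inner sum is submultiplicative at each point $x$. Factoring out $e^{-z\tau(x)}$ therefore gives, for $\omega\ge1$ and complex $\tau$,
\begin{equation}\label{eq:exp}
\|e^{-z\tau}\|_{\rho/\omega}\le\sup|e^{-z\tau}|\cdot\exp\big(|z|\,\|\tau\|_\rho/\omega\big).
\end{equation}
The next lemma uses subexponential Fourier weights, as in \cite{Je}.

\begin{lem}\label{lem:det}
Fix $\rho>0$ and let $\omega\ge1$. There is a linear map $g\mapsto L_g$ into the trace class operators on $\ell^2(\Z^{2d})$ such that $\|L_g\|_{\rm Tr}\le C\omega^{4d}\|g\|_{\rho/\omega}$ and
\begin{equation}\label{eq:trace}
\operatorname{Tr}L_g^k=\frac1{|\det(1-f^k)|}\sum_{f^kx=x}\ \prod_{t=0}^{k-1}g(f^tx)\qquad(k\ge1).
\end{equation}
\end{lem}

\begin{proof}
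In the Fourier basis, $u\mapsto g\cdot u\circ f$ has matrix $\hat g(\nu'-f^\top\nu)$, and $|\hat g(l)|\le2\|g\|_{\rho/\omega}e^{-\sqrt{\rho|l|_\infty/\omega}}$. Split $\nu=\nu_u+\nu_s$ along the expanding and contracting spaces of $f^\top$, with a norm in which the eigenvectors are orthonormal. For $l=\nu'-f^\top\nu$ and large $\ell$,
\[
\sqrt{|\nu'_s|}+\sqrt{|\nu_u|}\le\tfrac14\big(\sqrt{|\nu_s|}+\sqrt{|\nu_u'|}\big)+C\sqrt{|l|}.
\]
So the weight $W(\nu)=\exp\big(\sqrt{|\nu_s|/\omega'}-\sqrt{|\nu_u|/\omega'}\big)$ satisfies
\[
\sqrt{\omega'}\,\log\frac{W(\nu')}{W(\nu)}\le-\tfrac12\big(\sqrt{|\nu|}+\sqrt{|\nu'|}\big)+C\sqrt{|l|}.
\]
Take $\omega'=C'\omega$ with $C'$ large, and let $L_g$ be the matrix conjugated by $W$. The sum of the moduli of its entries is at most $C\omega^{4d}\|g\|_{\rho/\omega}$. The diagonal entries of $L_g^k$ are the Fourier coefficients of $\prod_tg\circ f^t$ on the lattice $(1-f^k)^\top\Z^{2d}$. Poisson summation gives \eqref{eq:trace}.
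\end{proof}

Put $D(g)=\det(1-L_g)$. It depends holomorphically on $g$, and $\log|D(g)|\le C\omega^{4d}\|g\|_{\rho/\omega}$. The right side of \eqref{eq:trace} is an average over fixed points. So the eigenvalues of $L_g$ have modulus at most $\sup|g|$, and
\begin{equation}\label{eq:small}
\big|\log|D(g)|\big|\le\log2\qquad\text{if }\sup|g|\le\tfrac12 .
\end{equation}
By \eqref{eq:trace}, $z\mapsto D(e^{-z\tau})$ is the dynamical determinant of the suspension flow. Its zeros are the resonances for $V=0$, with multiplicity \cite{GLP,DZ}.

\subsection{A model on a horseshoe}

The function $m_0$ is Lipschitz, vanishes for $\gamma\ge0$, and is constant for very negative $\gamma$. So there are $\epsilon_1>0$ and a finite set $\mathcal D\subset(-\infty,0)$ with the following property. Whenever $m_0(\gamma)>\epsilon$, some $\gamma_0\in\mathcal D$ satisfies $\gamma_0-\epsilon_1>\gamma$ and $m_0(\gamma_0)>m_0(\gamma)-\epsilon/2$.

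Fix $\gamma_0\in\mathcal D$. The number $m_0(\gamma_0)$ is the maximum of $\sum2u_i/\lambda_i^0$ over $0\le u_i\le\lambda_i^0$ with $\sum u_i\le\min\{|\gamma_0|,\frac12\sum\lambda_i^0\}$. For such $u_i$ there are $v_i\in[0,\lambda_i^0-u_i]$ with $\sum v_i=\sum u_i$. Shrinking both vectors slightly and decreasing $\epsilon_1$, we get $u_i,v_i\ge0$ with
\[
u_i+v_i+3\epsilon_1<\lambda_i^0,\qquad0<\sum u_i<\sum v_i<|\gamma_0|,\qquad s(\gamma_0):=\sum\frac{2u_i}{\lambda_i^0}>m_0(\gamma_0)-\frac\epsilon2 .
\]
Put $R=\lfloor e^{\epsilon_1\ell}\rfloor$, $q_i=\lfloor e^{u_i\ell}\rfloor$ and $P_i=\lfloor e^{v_i\ell}\rfloor$. For large $\ell$ we have $R^3q_iP_i\le\alpha_i$, and the set of \emph{labels}
\[
\mathcal C=\prod_i\mathcal C_i,\qquad\mathcal C_i=\{-Rq_i,\dots,-R,0,R,\dots,Rq_i\},
\]
can be injected into $\prod_i\Z/P_i\Z$. Fix such an injection.

Choose a nonzero $\Upsilon\in C_c^\infty((\frac14,\frac13)^d;[0,1])$, independent of $\ell$, with disjoint supports for different $\gamma_0\in\mathcal D$. A \emph{digit} for $\gamma_0$ is a vector $\sn\in\Z^d$ with $\sn/\sM\in\operatorname{supp}\Upsilon$ whose residue class modulo $(P_i)$ is the image of a label. We call that label $\sC(\sn)$. For each digit let
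\[
U_\sn=\big\{(x_{-1},x_0):\ x_{-1},\ x_0,\ \sM x_0-x_{-1}-\sn\in[\tfrac15,\tfrac25]^d\big\},
\]
and define $U'_\sn$ in the same way with $[\frac1{10},\frac12]$. We use these real representatives of $x_{-1},x_0$. The sets $U_\sn'$ are disjoint. An orbit that visits $U'_{\sn_t}$ at each time $t$ solves $\sM x_t-x_{t+1}-x_{t-1}=\sn_t$ over the reals. The unique bounded solution is
\begin{equation}\label{eq:green}
x_t=G\sum_{t'\in\Z}\alpha^{-|t'|}\sn_{t+t'},\qquad G_i=(\alpha_i-\alpha_i^{-1})^{-1}.
\end{equation}
Since $G_i\sum\alpha_i^{-|t'|}=1/(\sM_i-2)$, this solution lies in $[\frac15,\frac25]^d$. So every sequence of digits is realized by exactly one such orbit, and that orbit visits the smaller sets $U_{\sn_t}$.

Take cutoffs $0\le\chi_\sn\le1$ of Gevrey class $3/2$, supported in $U'_\sn$ and equal to $1$ on $U_\sn$. Fix $\rho$ so small that $\|\chi_\sn\|_\rho\le3/2$ for all digits. For small $\epsilon_2>0$ and then small $\eta>0$, let $\mathcal T$ be the set of real functions $\tau$ with $\|\tau\|_\rho<\infty$ and $\sup|\tau-\ell|<\epsilon_2$ such that
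\[
\tau=\ell+\tau_\sn-\eta\,\sC(\sn)\cdot x_0\quad\text{on }U_\sn
\]
for some constants $\tau_\sn$ and for the digits of all $\gamma_0\in\mathcal D$. This is a nonempty open subset of a closed affine subspace of a Banach space, so it is a Baire space. We take $\epsilon_2$ and $\eta$ so small that $e^{|\gamma_0\tau_\sn|}\le4/3$.

\begin{prop}\label{prop:model}
Let $\ell$ be large and $\eta$ small. Let $\tau\in\mathcal T$ and $\gamma_0\in\mathcal D$, and put $\omega=2\pi T_j/\eta$ and $z_0=\gamma_0+i\omega$, with $j$ as in \eqref{eq:cheb}. There is a function $\chi$, constant on each $U_\sn$, with $\|\chi\|_\rho\le\frac12$, such that $L_{\chi e^{-z_0\tau}}$ has at least $c\,\omega^{s(\gamma_0)}$ eigenvalues of modulus at least $4$. The constant $c$ does not depend on $j$.
\end{prop}

\begin{proof}
Take $\chi=\frac14\sum_\sn\Upsilon(\sn/\sM)e^{z_0\tau_\sn+i\omega\ell}\chi_\sn$, the sum being over the digits for $\gamma_0$. On $U_\sn$ the weight $g=\chi e^{-z_0\tau}$ equals
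\[
\tfrac14e^{-\gamma_0\ell}\,\Upsilon(\sn/\sM)\,\mathrm e\big((T_j+\eta')\,\sC(\sn)\cdot x_0\big),\qquad\eta'=\frac{\gamma_0\eta}{2\pi i}.
\]
The points that contribute to \eqref{eq:trace} correspond to periodic sequences of digits $(\sn_t)$. Write $\sC_t=\sC(\sn_t)$. Labels are integer vectors, so \eqref{eq:cheb} gives, for sums over one period,
\[
\sum_t(T_j+\eta')\,\sC_t\cdot x_t\equiv\sum_t\kappa_t\cdot x_t\pmod1,\qquad\kappa_t=\kappa^0_t+\eta'\sC_t,\quad\kappa^0_{t,i}=\sC_{t-j_i,i}+\sC_{t+j_i,i}.
\]
By \eqref{eq:green},
\[
\sum_t\kappa_t\cdot x_t=\sum_tG\cdot(\sn_t\kappa_t+\sn_ta_t+\kappa_tb_t),
\]
where $(a_t,b_t)$ is the periodic solution of $a_{t+1}=(a_t+\kappa_t)/\alpha$, $b_{t+1}=(b_t+\sn_t)/\alpha$.

\emph{An operator with the same traces.} On the Hardy space of the polydisc $|a_i|<R^{-1}$, $|b_i|<R$, define
\[
(C_{\sn,\kappa}F)(a,b)=\mathrm e\big(G\cdot(\sn a+\kappa b)\big)\,F\Big(\frac{a+\kappa}\alpha,\frac{b+\sn}\alpha\Big).
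\]
We have $|\kappa_i|/\alpha_i=O(R^{-2})$ and $|\sn_i|/\alpha_i=O(1)$. So the affine map sends the polydisc into $O(1/R)$ times itself, and the exponential factor is $1+O(1/R)$. Testing on monomials gives $C_{\sn,\kappa}=\pi_0+O(1/R)$ in trace norm, where $\pi_0F=F(0)$ is the orthogonal projector onto constants. This estimate holds, holomorphically in $\sn$, for complex $\sn$ with $|\sn_i|<2\sM_i$.

The trace of a product of $k$ such operators is the product of the exponential factors along the periodic orbit $(a_t,b_t)$, divided by $\prod_i(1-\alpha_i^{-k})^2$ \cite{Ru}. Note also that $|\det(1-f^k)|=\prod_i\alpha_i^k(1-\alpha_i^{-k})^2$.

Let $\mathcal Z=\prod_i\mathcal C_i^{2j_i}$. We view a state in $\mathcal Z$ as the list $(\sC_{t-j_i,i},\dots,\sC_{t+j_i-1,i})_{i}$. A transition drops the first entry of each of the $d$ lists and appends a new one. Let $S_{\sC,\kappa^0}$ be the $0$--$1$ matrix, with rows indexed by the current state, of the transitions for which $\sC_t=\sC$ and the dropped and appended entries add up to $\kappa^0$. It is a partial permutation matrix. Closed paths of transitions correspond to periodic sequences of labels. Hence $L_g$ has the same traces of powers, and so the same nonzero eigenvalues, as
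\[
\mathcal M=\frac{e^{-\gamma_0\ell}}{4\prod_i\alpha_i}\sum_{\sC,\kappa^0}S_{\sC,\kappa^0}\otimes\mathcal B_{\sC,\kappa^0},\qquad
\mathcal B_{\sC,\kappa^0}=\sum_{\sC(\sn)=\sC}\Upsilon(\sn/\sM)\,\mathrm e(G\cdot\sn\kappa)\,C_{\sn,\kappa},
\]
where $\kappa=\kappa^0+\eta'\sC$. The operators $\mathcal B_{\sC,\kappa^0}$ do not depend on $j$, and there are $e^{O(\ell)}$ of them.

\emph{Its spectrum.} First put $\eta'=0$. The sum defining $\mathcal B_{\sC,\kappa^0}$ runs over a coset of $\prod P_i\Z$. Suppose that $\kappa^0_i\ne0$ for some $i$. Under $\sn_i\mapsto\sn_i+P_i$ the phase increases by $G_iP_i\kappa_i^0$, whose modulus lies between $RP_i/(2\sM_i)$ and $1/2$. The $N$-th difference of $\Upsilon(\sn/\sM)C_{\sn,\kappa}$ in this direction is $O((P_i/\sM_i)^N)$, by Cauchy's estimates. Summation by parts gives
\[
\|\mathcal B_{\sC,\kappa^0}\|\le C_NR^{-N}\prod_i(\sM_i/P_i)\qquad\text{for all }N,
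\]
with $C_N$ independent of $\ell$. For $\kappa^0=0$, a Riemann sum gives
\[
\mathcal B_{\sC,0}=\prod_i(\sM_i/P_i)\Big(\pi_0\int\Upsilon+o(1)\Big)\qquad\text{as }\ell\to\infty .
\]
Since $\mathcal C_i=-\mathcal C_i$, the matrix $S=\sum_\sC S_{\sC,0}$ is a permutation matrix. Its summands have disjoint sets of rows and of columns, so the errors $o(1)$ do not add up. Therefore, for large $\ell$,
\[
\mathcal M=\mu_0\,(S\otimes\pi_0+\mathcal M'),\qquad\|\mathcal M'\|\le\tfrac18,\qquad\mu_0=\frac{e^{-\gamma_0\ell}}4\int\Upsilon\ \prod_i\frac{\sM_i}{\alpha_iP_i}\ge8 .
\]
The last inequality uses $\sum v_i<|\gamma_0|$. By continuity of the finitely many $\mathcal B_{\sC,\kappa^0}$ in $\eta'$, we still have $\|\mathcal M'\|\le\frac14$ for small $\eta$, uniformly in $j$.

The operator $S\otimes\pi_0$ is normal, with $\sharp\mathcal Z$ eigenvalues on the unit circle and the rest of its spectrum at $0$. So $\mathcal M$ has $\sharp\mathcal Z$ eigenvalues of modulus at least $\mu_0/2\ge4$. Finally,
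\[
\log\sharp\mathcal Z\ge\sum_i2j_iu_i\ell\ge s(\gamma_0)\,j\log\alpha_0=s(\gamma_0)\log\omega+O(1).\qedhere
\]
\end{proof}

\subsection{From the model to a time change}

Let $\Omega=\{w:\ \gamma_0-\epsilon_1<\Re w<2,\ |\Im w|<\frac12\}$.

\begin{prop}\label{prop:close}
Fix $\tau\in\mathcal T$ and $\gamma_0\in\mathcal D$, and let $\omega=2\pi T_j/\eta$ be large. There is $\tau'\in\mathcal T$ with $\|\tau'-\tau\|_\rho=O(\omega^{-1/2})$ whose suspension flow has at least $c\,\omega^{s(\gamma_0)}$ resonances in $i\omega+\Omega$.
\end{prop}

\begin{proof}
Let $\chi$ be given by Proposition \ref{prop:model}, and let $Z\ge c\,\omega^{s(\gamma_0)}$ be the number of eigenvalues of modulus at least $4$. By Jensen's formula,
\[
\mathcal J(g):=\frac1{2\pi}\int_0^{2\pi}\log|D(e^{it}g/2)|\,dt=\sum_{\zeta\in\operatorname{spec}L_g}\log_+\frac{|\zeta|}2 .
\]
This quantity is subharmonic along holomorphic families of weights, and vanishes if $\sup|g|\le2$. By \eqref{eq:exp}, all weights below have $\|g\|_{\rho/\omega}\le C$. So $\mathcal J$ and $\log|D|$ are at most $C\omega^{4d}$.

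\emph{Step 1: a weight of modulus one.} The functions $u_\xi=(\xi+\chi)/(1+\xi\bar\chi)$ depend holomorphically on $|\xi|<2$, and $u_0=\chi$. By the maximum principle there is $\xi$ with $|\xi|=1$ and $\mathcal J(u_\xi e^{-z_0\tau})\ge Z\log2$. For this $\xi$ we have
\[
u_\xi=e^{-i\theta},\qquad\theta=-\arg\xi+2\Im\log(1+\xi\bar\chi).
\]
Choose the argument so that $-\arg\xi\in[2\pi,4\pi]$. Then $\theta$ is real, $\theta\ge1$, $\|\theta\|_\rho\le C$, and $\theta$ is constant on each $U_\sn$.

\emph{Step 2: absorbing $\theta$ into the roof.} Let $\mathcal Q$ be the rectangle $|\Re\sigma|\le\sqrt\omega$, $-H\le\Im\sigma\le0$. For $\sigma\in\mathcal Q$ and $z\in i\omega+\overline\Omega$,
\[
\big|e^{-z\sigma/\omega}\big|=e^{\Im\sigma+o(1)} .
\]
We fix $H$ so large that all weights in Steps 2 and 3 have modulus at most $\frac12$ when $\Im\sigma\le1-H$. Seen from a point with bounded real part, the vertical sides of $\mathcal Q$ have harmonic measure $O(e^{-\sqrt\omega/H})$.

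The function $\sigma\mapsto\mathcal J(e^{-z_0(\tau+\sigma\theta/\omega)})$ is subharmonic and vanishes on the bottom side. The point $\sigma=i\omega/z_0$ lies in $\mathcal Q$ because $\gamma_0<0$, and there the function is at least $Z\log2$. Hence it is at least $Z/2$ at some point $\sigma_1$ of the top side. Put $\tau_1=\tau+\sigma_1\theta/\omega$, which is real. The eigenvalues of $L_{e^{-z_0\tau_1}}$ are bounded, so at least $cZ$ of them have modulus at least $2$.

\emph{Step 3: from eigenvalues to resonances.} Set
\[
U(\sigma,w)=\log\big|D\big(e^{-(i\omega+w)(\tau_1+\sigma/\omega)}\big)\big|,\qquad\Psi(w)=\int_{\text{top side}}U(\sigma,w)\,d\nu(\sigma),
\]
where $\nu$ is the harmonic measure of $\mathcal Q$ seen from $\sigma_*=i(1-H)$. Apply the Poisson--Jensen formula in $\sigma$, and use \eqref{eq:small} at $\sigma_*$ and on the bottom side. This gives
\[
\Psi(w)\ge-2+\sum_kG_{\mathcal Q}(\sigma_*,\sigma_k),
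\]
where $G_{\mathcal Q}\ge0$ is the Green function and the $\sigma_k$ are the zeros of the determinant in $\mathcal Q$.

For $w=\gamma_0$, each eigenvalue $\zeta$ of $L_{e^{-z_0\tau_1}}$ with $|\zeta|\ge2$ gives a zero $\omega(\log\zeta)/z_0=-i\log\zeta+o(1)$. These zeros satisfy $|\Re\sigma|\le4$ and $1-H\le\Im\sigma\le-\frac12$. On that set $G_{\mathcal Q}(\sigma_*,\cdot)$ is bounded below, uniformly in $\omega$. So $\Psi+2$ is a nonnegative subharmonic function on $\Omega$ with $\Psi(\gamma_0)+2\ge cZ$. By \eqref{eq:small}, it is at most $3$ on a disc $\Delta\Subset\Omega\cap\{\Re w>1\}$.

Write the Riesz decomposition $\Psi+2=\mathcal H-\int G_\Omega(\cdot,w')\,d\mathfrak m(w')$, with $\mathcal H$ harmonic. Then $\mathcal H\ge0$ and $\mathcal H(\gamma_0)\ge cZ$, so Harnack's inequality gives $\mathcal H\ge cZ$ on $\Delta$. Integrate over $\Delta$. Since $\int_\Delta G_\Omega(w,w')\,dw$ is bounded in $w'$, we obtain $\mathfrak m(\Omega)\ge cZ$.

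But $\mathfrak m(\Omega)$ is the integral, over real $\sigma$ with respect to $\nu$, of the number of zeros of $w\mapsto D(e^{-(i\omega+w)(\tau_1+\sigma/\omega)})$ in $\Omega$. So this number is at least $cZ$ for some real $\sigma_2$ with $|\sigma_2|\le\sqrt\omega$. Take $\tau'=\tau_1+\sigma_2/\omega$. The difference $\tau'-\tau$ is real, is constant on each $U_\sn$, and has norm $O(\omega^{-1/2})$. Hence $\tau'\in\mathcal T$.
\end{proof}

\subsection{End of the proof}

For $\gamma_0\in\mathcal D$ and an integer $k\ge3$, consider the set of $\tau\in\mathcal T$ for which there is $\omega>k$ with more than $\omega^{s(\gamma_0)}/\log\omega$ resonances in the open set $i\omega+\Omega$. This set is open by Rouch\'e's theorem, and dense by Proposition \ref{prop:close}. By Baire's theorem, some $\tau$ belongs to all these sets. For its suspension flow and every $\gamma_0\in\mathcal D$,
\[
\limsup_{\omega\to+\infty}\frac{\log_+N(\gamma_0-\epsilon_1,\omega)}{\log\omega}\ge s(\gamma_0)>m_0(\gamma_0)-\frac\epsilon2 .
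\]
Since $N(\gamma,\omega)$ is nonincreasing in $\gamma$, the choice of $\mathcal D$ gives the lower bound of Theorem \ref{thm:opt} whenever $m_0(\gamma)>\epsilon$. Otherwise that bound is trivial. \qed

\end{document}
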